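# The cohomology of Fano manifolds with nef tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Campana–Peternell conjecture predicts that a Fano manifold $X$ with nef tangent bundle is a rational homogeneous space. We prove two of its main topological consequences in every dimension: $h^{p,q}(X)=0$ for $p\ne q$, and $H^*(X,\mathbb Q)$ is a complete intersection. In particular $X$ is rationally elliptic, and its Euler characteristic lies between $n+1$ and $2^n$, where $n=\dim X$. This proves three conjectures of Arapura, Maxim and Wang. It also answers Ping Li's question on simultaneous positivity of Chern numbers for all compact Kähler manifolds with nef tangent bundle. The main theorem holds more generally for convex rationally connected manifolds.

## 1. Introduction

We work over $\mathbb C$. Campana and Peternell [CP] conjectured that a Fano manifold with nef tangent bundle has the form $G/P$. By Demailly, Peternell and Schneider [DPS], these Fano manifolds and complex tori are the building blocks of all compact Kähler manifolds with nef tangent bundle.

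A projective manifold $X$ is *convex* if $H^1(\mathbb P^1,f^*T_X)=0$ for every $f:\mathbb P^1\to X$. Nefness of $T_X$ implies convexity. Pandharipande [Pa] considered the homogeneity question for all convex rationally connected manifolds.

### Previous results

The Campana–Peternell conjecture is known in low dimension (see [CP, Wa1, Ka1] for $n\le5$) and under various extra hypotheses. These include:

- Picard number greater than $n-5$ [Ka2], or coindex three [Wa2];
- $X$ is a complete intersection [Pa] or is horospherical [LiQ];
- all elementary contractions are smooth $\mathbb P^1$-fibrations [OSWW];
- $X$ has a Kähler metric of semipositive bisectional curvature [Mok].

See [MOSWW] for a survey. Without extra hypotheses, the Chern numbers of a compact Kähler $n$-fold with nef tangent bundle satisfy
$$0\le c_n\le c_\mu\le c_1^n\qquad\text{for every partition }\mu\text{ of }n. \tag{1.1}$$
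This is [DPS, Cor. 2.6] together with [LZ, Thm. 2.9]. Li [Li] refined it by showing that the $c_\mu$ obey the reverse dominance order.

These inequalities do not decide whether $c_n>0$ in the Fano case. Li asked whether the Chern numbers are either all positive or all zero [Li, Question 7.2]. For nef tangent bundles he reduced this to the positivity of $c_n$ on Fano manifolds, and obtained it for $n\le5$ from the classification [Li, Prop. 7.6].

Arapura, Maxim and Wang conjectured that a Fano manifold with nef tangent bundle has $h^{p,q}=0$ for $p\ne q$ and has no odd cohomology. They also conjectured that $(-1)^p\chi(\Omega^p)\ge0$ on every compact Kähler manifold with nef tangent bundle [AMW, Conjectures 1.9, 1.10 and 1.6]. They verified these statements for semipositive bisectional curvature.

### New results

**Theorem A.** *Let $X$ be a Fano manifold with nef tangent bundle or, more generally, a convex rationally connected projective manifold. Let $n=\dim X\ge1$.*

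1. *$H^{p,q}(X)=0$ for all $p\ne q$.*
2. *The rational cohomology ring is a complete intersection:
$$H^*(X,\mathbb Q)\cong\mathbb Q[x_1,\dots,x_r]/(f_1,\dots,f_r),$$
where $\deg x_i=2a_i$ and the $f_i$ form a homogeneous regular sequence of degrees $2d_i$.*
3. *$X$ is rationally elliptic, that is, $\bigoplus_{k\ge2}\pi_k(X)\otimes\mathbb Q$ is finite-dimensional.*

**Corollary B.** *For $X$ as in Theorem A,*
$$\sum_k b_{2k}(X)\,t^k=\prod_{i=1}^r\frac{1-t^{d_i}}{1-t^{a_i}},\qquad 1\le b_{2k}(X)\le\binom nk\quad(0\le k\le n).$$
*Moreover $c_n$ divides $c_1c_{n-1}$, and*
$$n+1\le c_n\le 2^n,\qquad n\,c_n\le c_1c_{n-1}\le\binom{n+1}2c_n .$$
*Each bound is attained by $\mathbb P^n$ or by $(\mathbb P^1)^n$.*

**Corollary C.** *Let $X$ be a compact Kähler $n$-fold with nef tangent bundle. Either $X$ is Fano and every Chern number is at least $n+1$, or every Chern number vanishes. In both cases $(-1)^p\chi(X,\Omega^p_X)\ge0$ for all $p$, and $\bigoplus_{k\ge2}\pi_k(X)\otimes\mathbb Q$ is finite-dimensional.*

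This proves the three conjectures of [AMW] quoted above and the nef tangent case of Li's question. We do not prove homogeneity, and we do not treat the cotangent case of Li's question.

### The method

We study spaces of chains of rational curves. These are analogues of the Bott–Samelson varieties used in [OSWW]. We have no control over the Hodge numbers of the parameter spaces of the curves, so we work only with an extreme corner of the Hodge diamond of each chain space.

A suitably chosen class of type $(p,q)$ on $X$ with $p>q$ takes the same value at both ends of a chain, after multiplication by any corner class. On the other hand, a determinantal Khovanskii–Teissier inequality shows that corner classes survive when both ends of a long chain are fixed. These two facts are incompatible, which proves (1).

For (2), we regard the cohomology of a chain space as a bimodule over $A=H^*(X,\mathbb Q)$. It is built from the diagonal bimodule $A$ by cones and direct summands. For a long chain it also contains $A\otimes A$ as a summand. By a theorem of Pollitz, this forces $A$ to be a complete intersection.

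## 2. Smooth families and chain spaces

A *smooth family of rational curves* on $X$ is a diagram
$$M\xleftarrow{\ \pi\ }U\xrightarrow{\ e\ }X$$
of connected projective manifolds in which $\pi$ and $e$ are smooth and every fibre of $\pi$ is $\mathbb P^1$. Its *class* is
$$\ell=e_*\pi^*[\mathrm{pt}_M]\in H^{2n-2}(X,\mathbb Q).$$

We prove Theorem A in the following more general form.

**Theorem D.** *Let $X$ be a rationally connected projective manifold of dimension $n\ge1$. If classes of smooth families of rational curves span $H^{2n-2}(X,\mathbb Q)$, then the conclusions of Theorem A hold.*

Fano manifolds are rationally connected [Ko, V.2]. Hence Theorem A follows from Theorem D and the next standard lemma.

**Lemma 2.1.** *A convex rationally connected projective manifold satisfies the hypothesis of Theorem D.*

*Proof.* Every rational curve is free. Indeed, a negative summand of $f^*T_X$ would give a nonzero $H^1$ after composing $f$ with a double cover of $\mathbb P^1$.

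It follows that each component $M$ of the normalized space of rational curves is smooth. Its universal family $U\to M$ is a smooth $\mathbb P^1$-fibration, and the evaluation $U\to X$ is smooth [Ko, II.1.7, II.2.12, II.2.15, II.3.5.4]. If $M$ is proper, then $M$ and $U$ are projective and we have a smooth family.

If $M$ is not proper, its members degenerate to a reducible or nonreduced cycle whose components are rational curves of smaller degree [Ko, II.2.2]. By induction on the degree, the class of every rational curve is a sum of classes of smooth families.

Finally, $H^{2,0}(X)=0$, so curve classes span $H^{2n-2}(X,\mathbb Q)$. On a rationally connected manifold, every curve class is a rational combination of classes of rational curves ([Ko, IV.3.13]; see also [TZ]). ∎

From now on, $X$ is as in Theorem D. It is simply connected, and $H^{p,0}(X)=0$ for $p>0$ [Deb, Cor. 4.18]. Fix a very ample class $H$. Fix smooth families $(M_i,U_i,\pi_i,e_i)$, for $1\le i\le\rho$, whose classes $\ell_i$ span $H^{2n-2}(X,\mathbb Q)$. Coefficients are complex unless otherwise indicated.

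We use Deligne's global invariant cycle theorem [Del, 4.1.1] in the following form. For a surjective morphism of projective manifolds, the image of the cohomology of the total space in that of a smooth fibre is the monodromy-invariant part.

Let $V\to X$ be a smooth morphism from a connected projective manifold, with fibre $F$. Since $X$ is simply connected, $F$ is connected and $H^*(V)\to H^*(F)$ is onto. Choose a bigraded subspace $L\subset H^*(V)$ that maps isomorphically onto $H^*(F)$. For any morphism $Y\to X$ from a projective manifold, the Leray–Hirsch theorem gives bigraded isomorphisms
$$H^*(V)=H^*(X)\otimes L,\qquad H^*(Y\times_XV)=H^*(Y)\otimes L. \tag{2.1}$$
In particular $H^*(V)$ is free over $H^*(X)$, and
$$H^*(Y\times_XV)=H^*(Y)\otimes_{H^*(X)}H^*(V).$$
These last two statements also hold over $\mathbb Q$.

Similarly, if $V\to W$ is a smooth $\mathbb P^1$-fibration of projective manifolds, then over $\mathbb Q$ or $\mathbb C$,
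$$H^*(V)=H^*(W)\oplus\kappa\, H^*(W),\qquad\kappa=c_1(T_{V/W}). \tag{2.2}$$

Put $Z_i=U_i\times_{M_i}U_i$. It has two evaluation maps $s,t:Z_i\to X$. For a word $w=i_1\cdots i_k$ in the letters $1,\dots,\rho$, define the *chain space*
$$Z_w=\{(z_1,\dots,z_k)\in Z_{i_1}\times\dots\times Z_{i_k}:\ t(z_j)=s(z_{j+1})\text{ for }j<k\}.$$
Its endpoint maps $s(z_1)$ and $t(z_k)$ are again denoted $s$ and $t$. For the empty word, put $Z_\emptyset=X$ and $s=t=\mathrm{id}$. Each $Z_w$ is a connected projective manifold, and $s$ and $t$ are smooth.

## 3. A log-concavity lemma

For $p=q=0$, the following lemma is a familiar consequence of the Khovanskii–Teissier inequalities. Step 1 of its proof is a geometric case of the descent lemma of [CKS].

**Lemma 3.1.** *Let $V$ be a connected projective manifold with $T=H^{p,q}(V)\ne0$ and $H^{p-1,q-1}(V)=0$. Let $a,b$ be first Chern classes of globally generated line bundles, and let $0\le j_0<j_1\le d$. Suppose that multiplication by $a^jb^{d-j}$ is injective on $T$ for $j=j_0$ and for $j=j_1$. Then it is injective for all $j_0\le j\le j_1$.*

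*Proof.* Put $N=\dim V$, $k=p+q$ and $\epsilon=(\sqrt{-1})^{p-q}(-1)^{k(k-1)/2}$. Fix a very ample class $\omega$.

**Step 1.** *Let $c=a^jb^{d-j}$, and let $\eta\in T$ satisfy $c\eta\ne0$. Then $d\le N-k$ and*
$$\epsilon\int_V\eta\,\bar\eta\,c\,\omega^{N-k-d}>0 .$$

Let $Y$ be the intersection of general members of the $d$ linear systems corresponding to the factors of $c$. It is smooth of pure dimension $y=N-d$, though possibly disconnected. The Gysin image of $\eta|_Y$ is $c\eta$, so $\eta|_Y\ne0$.

Let $I$ be the image of $H^*(V)\to H^*(Y)$. The total space of the universal family of such intersections is a fibre product of projective bundles over $V$, because the linear systems have no base points. Its cohomology is generated by $H^*(V)$ and the hyperplane classes of the linear systems. The latter vanish on $Y$. By the invariant cycle theorem, $I$ is therefore the monodromy-invariant part of $H^*(Y)$.

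The hard Lefschetz isomorphisms for $\omega|_Y$ commute with monodromy, so hard Lefschetz holds on $I$. Also $I^{p-1,q-1}=0$. If $k>y$, then
$$I^{p,q}=\omega^{k-y}I^{y-q,y-p}\subset\omega I^{p-1,q-1}=0,$$
contradicting $\eta|_Y\neq0$. Thus $k\le y$, and
$$\omega^{y-k+1}\eta|_Y\in I^{y-q+1,y-p+1}=\omega^{y-k+2}I^{p-1,q-1}=0 .$$
So $\eta|_Y$ is nonzero and primitive. The Hodge–Riemann relations on $Y$ prove Step 1.

**Step 2.** The hypothesis and Step 1 give $d\le N-k$. For rational $\delta\ge0$, put $a_\delta=a+\delta\omega$ and $b_\delta=b+\delta\omega$. Define Hermitian forms on $T$ by
$$Q_j^\delta(\eta,\eta')=\epsilon\int_V\eta\,\overline{\eta'}\,a_\delta^j\,b_\delta^{d-j}\,\omega^{N-k-d}\qquad(0\le j\le d).$$
Let $\Delta_j(\delta)$ be the determinant of $Q^\delta_j$ in a fixed basis of $T$. We claim that, for $\delta>0$, the sequence $\Delta_j(\delta)$ is positive and log-concave.

Up to a positive factor, $Q_j^\delta$ is given by integration over a smooth $k$-dimensional complete intersection of very ample divisors. By weak Lefschetz, $T$ injects into the cohomology of this intersection, and its $H^{p-1,q-1}$ vanishes. The image of $T$ is therefore primitive, so $Q_j^\delta$ is positive definite.

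Now let $0<j<d$. Choose a smooth complete intersection $W$ of very ample divisors with
$$[W]=m\,a_\delta^{j-1}b_\delta^{d-j-1}\omega^{N-k-d},\qquad m>0.$$
It has dimension $k+2$. Weak Lefschetz gives $H^{p,q}(W)=T$ and $H^{p-1,q-1}(W)=0$.

On $H^{p+1,q+1}(W)$ consider the form $G(u,v)=\frac\epsilon m\int_Wu\bar v$. The Lefschetz decomposition for $a_\delta$ is
$$H^{p+1,q+1}(W)=a_\delta T\oplus P,$$
where $P$ is the primitive part. This decomposition is $G$-orthogonal, and $G$ is negative definite on $P$.

Define $D\in\operatorname{End}(T)$ by the condition $b_\delta\eta-a_\delta D\eta\in P$. Then
$$Q_j^\delta(\eta,\eta')=G(b_\delta\eta,a_\delta\eta')=Q_{j+1}^\delta(D\eta,\eta'),$$
$$Q_{j-1}^\delta(\eta,\eta)=G(b_\delta\eta,b_\delta\eta)\le Q_{j+1}^\delta(D\eta,D\eta).$$
Taking determinants gives $\Delta_j=\det D\cdot\Delta_{j+1}$ and $\Delta_{j-1}\le|\det D|^2\Delta_{j+1}$. Hence $\Delta_{j-1}\Delta_{j+1}\le\Delta_j^2$, which proves the claim.

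**Step 3.** For $j_0<j<j_1$ and $\delta>0$, log-concavity gives
$$\Delta_j(\delta)^{\,j_1-j_0}\ \ge\ \Delta_{j_0}(\delta)^{\,j_1-j}\,\Delta_{j_1}(\delta)^{\,j-j_0}.$$
By continuity this also holds at $\delta=0$, where the right side is positive by Step 1. So $Q^0_j$ is nondegenerate, and multiplication by $a^jb^{d-j}$ is injective on $T$. ∎

## 4. The Hodge numbers

### 4.1. Corner classes

Every nonzero $H^{p,q}(X)$ other than $H^{0,0}(X)$ has $q>0$. Put
$$\lambda_0=\max\{p/q:\ H^{p,q}(X)\ne0,\ q>0\}\ge1,$$
and fix an irrational number $\lambda>\lambda_0$. On any projective manifold, define the *height* of a class of type $(p,q)$ to be $p-\lambda q$. Heights add under products. Classes of type $(1,1)$ have negative height, and so do all classes of pure type and positive degree on $X$.

For a connected projective manifold $V$, let $T(V)$ be the nonzero space $H^{p,q}(V)$ of greatest height. It is unique because $\lambda$ is irrational. It has three properties.

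- **(T1)** Every class of positive height annihilates $T(V)$. If $T(V)=H^{p,q}(V)$, then $H^{p-1,q-1}(V)=0$.
- **(T2)** In the setting of (2.1), $T(V)$ is the part of $L$ of greatest height. If $Y$ is connected, then $T(Y\times_XV)=T(Y)\otimes T(V)$.
- **(T3)** For a smooth $\mathbb P^1$-fibration $V\to W$, pullback identifies $T(W)$ with $T(V)$.

Property (T1) follows from maximality and $\lambda>1$. Property (T2) follows from (2.1), since $H^{>0}(X)$ has only negative heights. Property (T3) follows from (2.2).

For a word $w$ and a letter $i$, we have
$$Z_{wi}=\{(z,u,u')\in Z_w\times U_i\times U_i:\ t(z)=e_i(u),\ \pi_i(u)=\pi_i(u')\}.$$
This is a $\mathbb P^1$-fibration over $Z_w\times_XU_i$. By (T2) and (T3), pullback and product give an isomorphism
$$T(Z_{wi})=T(Z_w)\otimes T(M_i). \tag{4.1}$$

For a homogeneous class $\gamma\in H^*(X\times X)=H^*(X)\otimes H^*(X)$, put
$$K_w(\gamma)=\{\eta\in T(Z_w):\ (s,t)^*\gamma\cdot\eta=0\}.$$

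**Lemma 4.1.** *Let $\gamma\in H^*(X\times X)$ and $c\in H^*(X)$ be homogeneous of even degree. Under (4.1),*

1. *$K_{wi}(\gamma)\subset K_w(\gamma)\otimes T(M_i)$;*
2. *$K_{wi}(c\otimes[\mathrm{pt}])\subset K_w(c\otimes\ell_i)\otimes T(M_i)$.*

*Proof.* We drop the index $i$ from the family. Let $(\mu_j)$ be a basis of $T(M)$. By (T2) and (T3), the classes $\pi^*\mu_j$ form part of a Leray–Hirsch basis for $e:U\to X$. Write an element of $T(Z_{wi})$ as $\theta=\sum_j\eta_j\otimes\mu_j$.

(1) Suppose $\theta\in K_{wi}(\gamma)$. Restrict the equation $(s,t)^*\gamma\cdot\theta=0$ to $\{u=u'\}\cong Z_w\times_XU$. There the endpoint maps factor through those of $Z_w$, so
$$\sum_j\big((s,t)^*\gamma\cdot\eta_j\big)\cdot\pi^*\mu_j=0.$$
By (2.1) each coefficient vanishes. Thus every $\eta_j$ lies in $K_w(\gamma)$.

(2) Let $g:Z_{wi}\to Z_w$ and $h:Z_{wi}\to U$ be the projections to $z$ and $u'$. If $\theta\in K_{wi}(c\otimes[\mathrm{pt}])$, then
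$$\sum_jg^*(s^*c\cdot\eta_j)\cdot h^*\big(\pi^*\mu_j\cdot e^*[\mathrm{pt}]\big)=0. \tag{4.2}$$
The classes $\pi^*\mu_j\cdot e^*[\mathrm{pt}]$ all have the same degree, and they are linearly independent by (2.1). Poincaré duality on $U$ provides classes $\nu_k$ with
$$\pi^*\mu_j\cdot e^*[\mathrm{pt}]\cdot\nu_k=\delta_{jk}[\mathrm{pt}_U].$$
Multiplying (4.2) by $h^*\nu_k$ gives
$$g^*(s^*c\cdot\eta_k)\cdot h^*[\mathrm{pt}_U]=0.$$
Integration along the fibres of a smooth proper map commutes with base change. Applying this to $\pi$ and then to $e$, we get
$$g_*h^*[\mathrm{pt}_U]=t^*e_*\pi^*\pi_*[\mathrm{pt}_U]=t^*\ell.$$
The projection formula now gives $s^*c\cdot t^*\ell\cdot\eta_k=0$ for every $k$. ∎

### 4.2. Fixing both ends of a chain

**Proposition 4.2.** *There is a word $w$ with $K_w([\mathrm{pt}]\otimes[\mathrm{pt}])=0$. For this word, $(s,t):Z_w\to X\times X$ is surjective.*

*Proof.* The class $H^n$ is a positive multiple of $[\mathrm{pt}]$. We show by induction on $m=0,\dots,n$ that some word $w$ satisfies
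$$K_w(H^m\otimes H^n)=0. \tag{4.3}$$
For $m=0$ the empty word works, since $T(X)=H^0(X)$.

Suppose that (4.3) holds for some $m<n$. Let $v$ be the word $w$ followed by its reverse. By Lemma 4.1(1), $K_v(H^m\otimes H^n)=0$. Reversal of chains is an automorphism of $Z_v$ that interchanges $s$ and $t$. Hence also $K_v(H^n\otimes H^m)=0$.

By (T1), Lemma 3.1 applies to $T(Z_v)$ with $a=s^*H$, $b=t^*H$, $d=m+n$, $j_0=m$ and $j_1=n$. It gives
$$K_v(H^{m+1}\otimes H^{n-1})=0.$$
Since $H^{n-1}$ is a linear combination of the $\ell_i$, it follows that
$$\bigcap_{i=1}^\rho K_v(H^{m+1}\otimes\ell_i)=0. \tag{4.4}$$

Let $v'$ be the word $v$ followed by the letters $1,2,\dots,\rho$. Fix $i$, and remove these letters one at a time from the right. Use Lemma 4.1(2) for the letter $i$ and Lemma 4.1(1) for the others. This yields
$$K_{v'}(H^{m+1}\otimes H^n)\subset K_v(H^{m+1}\otimes\ell_i)\otimes T(M_1)\otimes\dots\otimes T(M_\rho).$$
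The inclusion holds for every $i$, so its left side is zero by (4.4). This completes the induction.

The case $m=n$ is the first assertion. Since $T(Z_w)\ne0$, the point class of $X\times X$ has nonzero pullback to $Z_w$. Hence $(s,t)$ is surjective. ∎

### 4.3. Proof of Theorem D, conclusion (1)

Suppose that some Hodge number off the diagonal is nonzero. By Hodge symmetry, $\lambda_0>1$. Choose $0\ne\alpha\in H^{p,q}(X)$ with $q>0$ and $p=\lambda_0q$. The height of type $(p-1,q-1)$ is
$$(\lambda_0-1)-(\lambda-\lambda_0)(q-1).$$
So far $\lambda>\lambda_0$ has been an arbitrary irrational number. Choose it close enough to $\lambda_0$ that this height is positive.

By (2.2), we can write
$$e_i^*\alpha=\pi_i^*\alpha_i'+\kappa_i\,\pi_i^*\alpha_i'',\qquad\alpha_i''\in H^{p-1,q-1}(M_i).$$
The two projections $\mathrm{pr}_1,\mathrm{pr}_2:Z_i\to U_i$ agree after composition with $\pi_i$. Therefore, on $Z_i$,
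$$t^*\alpha-s^*\alpha=(\mathrm{pr}_2^*\kappa_i-\mathrm{pr}_1^*\kappa_i)\cdot\alpha_i''.$$

Sum this identity over the links of a chain. On any $Z_w$, the class $t^*\alpha-s^*\alpha$ then lies in the ideal generated by pullbacks of the $\alpha_i''$. These pullbacks have positive height. By (T1),
$$(s,t)^*(1\otimes\alpha-\alpha\otimes1)\cdot T(Z_w)=0 .$$

Choose $\alpha^\vee\in H^*(X)$ with $\alpha\cdot\alpha^\vee=[\mathrm{pt}]$. Since $\alpha\cdot[\mathrm{pt}]=0$, we have
$$(1\otimes\alpha-\alpha\otimes1)\cdot([\mathrm{pt}]\otimes\alpha^\vee)=[\mathrm{pt}]\otimes[\mathrm{pt}].$$
Hence $K_w([\mathrm{pt}]\otimes[\mathrm{pt}])=T(Z_w)\ne0$ for every word $w$. This contradicts Proposition 4.2. ∎

## 5. The cohomology ring

In this section coefficients are rational. By §4, the ring $A=H^*(X,\mathbb Q)$ is concentrated in even degrees. It is therefore a commutative Artinian local ring. Put $A^e=A\otimes_{\mathbb Q}A$. We regard $A$ as an $A^e$-module by multiplication, and $H^*(Z_w)$ as an $A^e$-module through $(s,t)^*$. We ignore the gradings of modules.

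For an object $C$ of a derived category, $\operatorname{thick}(C)$ denotes the smallest full subcategory containing $C$ that is closed under isomorphisms, shifts, cones and direct summands. We use the following theorem, which answered a question of Dwyer, Greenlees and Iyengar.

**Theorem 5.1** (Pollitz [Po]). *A commutative Noetherian local ring $S$ is a complete intersection if and only if, for every nonzero $C\in D^b(\operatorname{mod}S)$, the category $\operatorname{thick}(C)$ contains a nonzero perfect complex.*

The idea of checking this condition on the diagonal bimodule appears in [BILP]. The two quotients in the next proof are familiar from the theory of Soergel bimodules.

**Lemma 5.2.** *For each $i$, the module $H^*(Z_i)$ belongs to $\operatorname{thick}(A)\subset D^b(\operatorname{mod}A^e)$.*

*Proof.* Put $R=H^*(U_i)$ and $R'=H^*(M_i)$. By (2.2) and completing the square, we have $R=R'\oplus R'\tau$ for some class $\tau$ of degree two with $\tau^2=\sigma\in R'$. Then
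$$B:=H^*(Z_i)=R\otimes_{R'}R=R'[\tau_1,\tau_2]/(\tau_1^2-\sigma,\ \tau_2^2-\sigma).$$
The elements $z_\pm=\tau_1\pm\tau_2$ are central and satisfy $z_+z_-=0$. Each of $\{1,z_+\}$ and $\{1,z_-\}$ is a basis of $B$ over the first copy of $R$. Put
$$B_+=B/z_-B,\qquad B_-=B/z_+B.$$
The first copy of $R$ maps isomorphically onto each of these quotients. Thus multiplication by $z_\pm$ induces an injective $A^e$-linear map $j_\pm:B_\pm\to B$, with image $z_\pm B$ and cokernel $B_\mp$. The composite $B_\pm\to B\to B_\pm$ is multiplication by $2\tau_1$.

In $B_+$ the two copies of $R$ are identified, so the two actions of $A$ agree. Since $R$ is free over $A$, the $A^e$-module $B_+$ is a finite direct sum of copies of $A$. In particular $B_+\in\operatorname{thick}(A)$.

Now consider the two-term complex
$$B_+\oplus B_-\xrightarrow{\ (j_+,\,j_-)\ }B .$$
It has two acyclic subcomplexes, $B_-\to z_-B$ and $B_+\to z_+B$. Taking the quotient by each of them gives an isomorphism in the derived category:
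$$\operatorname{Cone}(2\tau_1:B_+\to B_+)\ \cong\ \operatorname{Cone}(2\tau_1:B_-\to B_-).$$
The left side belongs to $\operatorname{thick}(A)$, hence so does the right side.

By the octahedral axiom, $\operatorname{Cone}(\tau_1^k:B_-\to B_-)$ belongs to $\operatorname{thick}(A)$ for every $k\ge1$. For large $k$ we have $\tau_1^k=0$, and this cone is $B_-\oplus B_-[1]$. Hence $B_-\in\operatorname{thick}(A)$. The exact sequence $0\to B_-\to B\to B_+\to0$ finishes the proof. ∎

### Proof of Theorem D, conclusions (2) and (3)

Let $C\in D^b(\operatorname{mod}A)$ be nonzero. The functor $E\mapsto E\otimes_A^{\mathbf L}C$ from $D(A^e)$ to $D(A)$ is exact and sends $A$ to $C$. The bimodule $H^*(Z_i)$ is free over $A$ on each side, by (2.1). So Lemma 5.2 gives
$$H^*(Z_i)\otimes_AC\in\operatorname{thick}(C).$$
For $w=i_1\cdots i_k$, Leray–Hirsch gives
$$H^*(Z_w)=H^*(Z_{i_1})\otimes_A\dots\otimes_AH^*(Z_{i_k}).$$
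By iteration,
$$H^*(Z_w)\otimes_AC\in\operatorname{thick}(C)\qquad\text{for every word }w. \tag{5.1}$$

By Proposition 4.2, we may choose $w$ so that $f=(s,t):Z_w\to X\times X$ is surjective. Let $d$ be the dimension of its general fibre, and let $\omega$ be an ample class on $Z_w$. Then $f_*(\omega^d)\in H^0(X\times X)$ is a positive number. By the projection formula, the map
$$\xi\longmapsto f_*(\omega^d\xi)\big/f_*(\omega^d)$$
is an $A^e$-linear retraction of $f^*:A^e\to H^*(Z_w)$.

Thus $A^e$ is a direct summand of $H^*(Z_w)$, and (5.1) gives
$$A\otimes_{\mathbb Q}C=A^e\otimes_AC\in\operatorname{thick}(C).$$
Here $A$ acts on the first factor. So $A\otimes_{\mathbb Q}C$ is isomorphic in $D(A)$ to a nonzero finite direct sum of shifts of $A$. By Theorem 5.1, $A$ is a complete intersection.

Choose minimal homogeneous generators $x_1,\dots,x_r$ of $A$. The ring $A$ is an Artinian complete intersection, so by the graded Nakayama lemma the ideal of relations has $r$ homogeneous generators $f_1,\dots,f_r$. They form a regular sequence and lie in $(x_1,\dots,x_r)^2$. This proves (2).

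For (3), consider the Koszul algebra
$$\mathbb Q[x_1,\dots,x_r]\otimes\Lambda(y_1,\dots,y_r),\qquad dx_i=0,\quad dy_i=f_i.$$
Its cohomology is $A$, because the $f_i$ form a regular sequence. Map it to the rational polynomial forms on $X$ by choosing cocycles that represent the $x_i$ and primitives for the resulting forms $f_i$. This map is a quasi-isomorphism, so the Koszul algebra is the minimal Sullivan model of $X$. Since $X$ is simply connected, $\pi_*(X)\otimes\mathbb Q$ is dual to the span of the generators [FHT, §15]. It therefore has dimension $2r$. ∎

## 6. Proofs of the corollaries

### Proof of Corollary B

The formula for $P(t)=\sum_kb_{2k}t^k$ is the Hilbert series of a complete intersection. It shows that $P$, which is monic of degree $n=\sum_i(d_i-a_i)$, has all its roots $\theta_1,\dots,\theta_n$ on the unit circle. Hence $b_{2k}\le\binom nk$. Such estimates are standard for elliptic spaces; see [FHT, §32]. Also $b_{2k}\ge1$ for $0\le k\le n$, because $H^k\ne0$. Since $c_n=P(1)$, we obtain $n+1\le c_n\le2^n$.

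Let $v$ be the variance of the probability distribution $k\mapsto b_{2k}/c_n$. Its mean is $n/2$. The Libgober–Wood identity [LW] states that
$$\sum_k(-1)^k\binom k2\chi(X,\Omega_X^k)=\frac{n(3n-5)}{24}\,c_n+\frac1{12}\,c_1c_{n-1}.$$
By Theorem A(1), $(-1)^k\chi(X,\Omega_X^k)=b_{2k}$. The identity therefore becomes
$$\frac{c_1c_{n-1}}{c_n}=6v-\frac n2. \tag{6.1}$$

Variances add under products of generating polynomials, and the uniform distribution on $m$ consecutive integers has variance $(m^2-1)/12$. So $v=\frac1{12}\sum_i(d_i^2-a_i^2)$, and (6.1) gives
$$\frac{c_1c_{n-1}}{c_n}=\sum_{i=1}^r\left[\binom{d_i}2-\binom{a_i}2\right]\in\mathbb Z.$$

For the lower bound, we compute $v$ from the roots:
$$v=\Big(t\frac d{dt}\Big)^2\log P(t)\Big|_{t=1}=\sum_{j=1}^n\frac1{|1-\theta_j|^2}\ge\frac n4.$$
For the upper bound, hard Lefschetz shows that the distribution is symmetric and unimodal. It is thus a mixture of uniform distributions on subintervals of $\{0,\dots,n\}$ centred at $n/2$. Hence $v\le n(n+2)/12$. Substituting these two bounds into (6.1) gives
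$$n\le\frac{c_1c_{n-1}}{c_n}\le\binom{n+1}2.$$

Sharpness follows from $P(t)=1+t+\dots+t^n$ for $\mathbb P^n$ and $P(t)=(1+t)^n$ for $(\mathbb P^1)^n$. ∎

### Proof of Corollary C

If $c_1^n=0$, then all Chern numbers vanish by (1.1). By Riemann–Roch, so do all the $\chi(X,\Omega_X^p)$.

If $c_1^n>0$, then $X$ is Fano [DPS, Prop. 3.10]. Corollary B and (1.1) give $c_\mu\ge c_n\ge n+1$ for every partition $\mu$ of $n$. Theorem A(1) gives $(-1)^p\chi(X,\Omega_X^p)=b_{2p}>0$ for $0\le p\le n$.

Finally, by the main theorem of [DPS], some finite étale cover of $X$ is a smooth fibration over a complex torus, possibly a point. Its fibre $F$ is a point or a Fano manifold with nef tangent bundle. A torus is aspherical, so $\pi_k(X)\cong\pi_k(F)$ for $k\ge2$. Theorem A(3) completes the proof. ∎

## References

[AMW] D. Arapura, L. Maxim, B. Wang, *Hodge-theoretic variants of the Hopf and Singer conjectures*, arXiv:2310.14131.

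[BILP] B. Briggs, S. B. Iyengar, J. C. Letz, J. Pollitz, *Locally complete intersection maps and the proxy small property*, Int. Math. Res. Not. (2022).

[CKS] E. Cattani, A. Kaplan, W. Schmid, *$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure*, Invent. Math. 87 (1987).

[CP] F. Campana, T. Peternell, *Projective manifolds whose tangent bundles are numerically effective*, Math. Ann. 289 (1991).

[Deb] O. Debarre, *Higher-Dimensional Algebraic Geometry*, Springer, 2001.

[Del] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DPS] J.-P. Demailly, T. Peternell, M. Schneider, *Compact complex manifolds with numerically effective tangent bundles*, J. Algebraic Geom. 3 (1994).

[FHT] Y. Félix, S. Halperin, J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[Ka1] A. Kanemitsu, *Fano 5-folds with nef tangent bundles*, Math. Res. Lett. 24 (2017).

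[Ka2] A. Kanemitsu, *Fano $n$-folds with nef tangent bundle and Picard number greater than $n-5$*, Math. Z. 284 (2016).

[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[Li] P. Li, *Chern numbers on positive vector bundles and combinatorics*, arXiv:2501.08833.

[LiQ] Q. Li, *Pseudo-effective and nef cones on spherical varieties*, Math. Z. 280 (2015).

[LW] A. Libgober, J. Wood, *Uniqueness of the complex structure on Kähler manifolds of certain homotopy types*, J. Differential Geom. 32 (1990).

[LZ] P. Li, F. Zheng, *Chern class inequalities on polarized manifolds and nef vector bundles*, arXiv:2004.09224.

[Mok] N. Mok, *The uniformization theorem for compact Kähler manifolds of nonnegative holomorphic bisectional curvature*, J. Differential Geom. 27 (1988).

[MOSWW] R. Muñoz, G. Occhetta, L. E. Solá Conde, K. Watanabe, J. A. Wiśniewski, *A survey on the Campana–Peternell conjecture*, arXiv:1407.6483.

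[OSWW] G. Occhetta, L. E. Solá Conde, K. Watanabe, J. A. Wiśniewski, *Fano manifolds whose elementary contractions are smooth $\mathbb P^1$-fibrations*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

[Pa] R. Pandharipande, *Convex rationally connected varieties*, arXiv:math/0401065.

[Po] J. Pollitz, *The derived category of a locally complete intersection ring*, Adv. Math. 354 (2019).

[TZ] Z. Tian, H. R. Zong, *One-cycles on rationally connected varieties*, Compos. Math. 150 (2014).

[Wa1] K. Watanabe, *Fano 5-folds with nef tangent bundles and Picard numbers greater than one*, arXiv:1208.3302.

[Wa2] K. Watanabe, *Fano manifolds of coindex three admitting nef tangent bundle*, arXiv:1904.10185.
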